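\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
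\newcommand{\bX}{\mathbf{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\title{A Folk Theorem for Mean Field Games with Volatility Control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study the large population limit of closed loop Nash equilibria when the players control their volatility. Under drift control, approximate closed loop equilibria are known to accumulate only at weak mean field equilibria. We show that this fails under volatility control, even for Markovian strategies, uniformly elliptic noise and smooth monotone costs, and we identify what replaces it. A regular feedback is a limit of Markovian approximate equilibria if and only if its drift is optimal given its volatility and it is individually rational with respect to a threat value on the Wasserstein space. In one example, an arbitrarily small dependence of the volatility on the control makes the solution of the mean field \emph{control} problem a limit of Nash equilibria. The main tool is a memory component of Markovian strategies: by modulating their volatilities at a fine scale, a vanishing fraction of the players can store and update information in their current positions, in a way that withstands both the noise and a deviating player.

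\medskip
\noindent{\bf Keywords:} Mean field games, mean field control, volatility control, closed loop equilibria, convergence problem, folk theorem, Wasserstein space
\end{abstract}

\section{Introduction}

In this paper we consider $N$-player games of mean field type in which each player chooses the drift and the volatility of her state as functions of the current states of all players. We ask which behaviors can be limits of Nash equilibria as $N\to\infty$. Mean field game theory rests on the answer that only mean field equilibria can. For drift control this is a theorem of Lacker \cite{L20}, which covers approximate equilibria and needs no monotonicity, provided that mean field equilibria are understood in a weak sense. We prove that the answer is different when the volatility is controlled. Our result, Theorem \ref{thm-main}, has the following features:
\begin{itemize}
\item It is a characterization. A regular feedback is a limit of approximate equilibria if and only if two conditions hold: no player gains by changing her drift while keeping her volatility, and no player is ever worse off than the population could make her. Optimality of the volatility is not required.
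\item The equilibria are Markovian, the horizon is finite, and the noise is uniformly elliptic. Nobody observes past positions or the actions of others.
\item Any amount of volatility control suffices. If the volatility determines the control, however weakly it depends on it, then the first condition is void and only individual rationality remains.
\item Monotonicity does not help. In Proposition \ref{prop-example} the costs are smooth and monotone and the mean field equilibrium is unique. Yet the limits contain a whole ball of feedbacks, including the social optimum.
\end{itemize}

For a single planner, volatility control is by now well understood. Zhou-Touzi-Zhang \cite{ZTZ} characterize the value function of mean field control problems with drift and volatility controls by an HJB equation, under Lipschitz assumptions. They work with open loop controls, expect closed loop controls to give the same value, and set games aside as being of a different nature. Our results show that for games the closed loop and open loop limits differ, and that mean field control reappears inside the game in two ways. It enters the threat which sustains the equilibria, and its solution can itself be an equilibrium limit.

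The reason is that volatility, unlike drift, can be observed. A change of drift by one player changes the law of the system by a density which is bounded in $\mathbb L^2$, uniformly in $N$. A change of volatility shows at once in the quadratic variation, so it can be punished by players who see the whole path. Markovian players, however, can neither compute a quadratic variation nor remember that a punishment is under way. The heart of the paper is Theorem \ref{thm-memory}, which removes this obstruction: Markovian strategies can run an arbitrary automaton with $N^{1/4}$ bits of memory and a polynomially fast clock, at vanishing cost. This memory is far too small to record $N$ positions. We show that $O(\log N)$ bits are nevertheless enough to detect a profitable deviation and to identify its author.

We should state the scope precisely. As in \cite{L20}, the equilibria are $\e_N$-Nash equilibria for a given initial law, with $\e_N\to0$. We claim nothing about exact or subgame perfect equilibria. The characterization concerns limits given by one regular feedback, and we do not describe random or heterogeneous limits. We work on the torus, without common noise.

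The paper is organized as follows. After a literature review, we formulate the game in Section \ref{sect-model} and construct the threat value in Section \ref{sect-threat}. Section \ref{sect-memory} introduces the memory component. In Section \ref{sect-main} we state the main theorem and prove that its conditions are necessary. Section \ref{sect-MFC} draws the consequences for mean field games and mean field control. Sufficiency is proved in Sections \ref{sect-store} and \ref{sect-monitor}, and two technical lemmas are proved in the Appendix.

\medskip
\noindent{\bf Some literature review on the convergence problem.} Mean field games go back to Lasry-Lions \cite{LL} and Huang-Malham\'e-Caines \cite{HMC}. The limits of open loop equilibria were characterized by Lacker \cite{L16} and Fischer \cite{F}. For closed loop equilibria, Cardaliaguet-Delarue-Lasry-Lions \cite{CDLL} proved convergence under monotonicity by means of the master equation. The general result \cite{L20} was extended to common noise by Lacker-Le Flem \cite{LLF}, and to interactions through the controls by Djete \cite{D}, who also proved that open loop and closed loop equilibria have the same limits. For the converse problem of building approximate equilibria from a mean field equilibrium, see Djete-Touzi \cite{DT} and the references therein. HJB equations on the Wasserstein space are studied, among many others, in \cite{BEHZ, DJS, ZTZ}.

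To our knowledge, the limits of closed loop equilibria with volatility control have not been identified before. The closest works compare with ours as follows:
\begin{itemize}
\item The works \cite{CDLL, D, L20, LLF} do not allow the volatility to be controlled.
\item Jackson-Tangpi \cite{JT} and Bayraktar-Horikawa \cite{BH} obtain convergence rates with volatility control, for equilibria described by forward-backward SDEs. They do not treat general closed loop equilibria.
\item Cardaliaguet-Rainer \cite{CR} obtain multiple mean field limits in an ergodic game, by trigger strategies which depend on the whole past. Buckdahn-Cardaliaguet-Rainer \cite{BCR} prove a folk theorem for two players who observe each other's controls.
\item In repeated games, Green \cite{G} and Fudenberg-Levine-Pesendorfer \cite{FLP} show that noisy observation makes small players strategically negligible. Our result shows that Brownian noise does not have this effect on volatility, even under Markovian play.
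\end{itemize}
Several ideas we use have earlier forms. Trigger strategies and individual rationality are those of the classical folk theorem, and their use for approximate equilibria on a finite horizon is due to Radner \cite{R}. Barlo-Carmona-Sabourian \cite{BCS} encode histories in small perturbations of actions in a noiseless repeated game. Reliable memory through redundancy and majority vote is due to von Neumann \cite{vN}. Incentives linear in the quadratic variation appear in Cvitani\'c-Possama\"\i-Touzi \cite{CPT}.

\medskip
\noindent{\bf Some notations.} Let $\T^d:=\R^d/\Z^d$, let $\Sd$ be the set of symmetric $d\times d$ matrices, and $M:M':=\operatorname{tr}(MM')$. The set $\cP$ of probability measures on $\T^d$ is compact under the Wasserstein distance $W_2$. We write $\la\phi,m\ra:=\int\phi\,dm$, and $m^N_\bx:=\frac1N\sum_i\delta_{x^i}$ for $\bx=(x^1,\dots,x^N)\in(\T^d)^N$. For $\alpha=(\beta,a)\in\R^d\times\Sd$ we set
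\[
\cL^\alpha\phi:=\beta\cdot D\phi+\tfrac12\,a:D^2\phi .
\]
The constants $C,c>0$ never depend on $N$. A term $o(1)$ tends to $0$ as $N\to\infty$, uniformly over the players and their deviations.

\section{Formulation of the $N$-player game}
\label{sect-model}

Fix $T>0$ and $m_0\in\cP$. A control is a pair $\alpha=(\beta,a)$, consisting of a drift and a diffusion matrix, in a set $\A\subset\R^d\times\Sd$. Denote
\[
\Sigma:=\{a:\ (\beta,a)\in\A\text{ for some }\beta\},\qquad \A_a:=\{\beta:\ (\beta,a)\in\A\}.
\]
The costs are $L:\T^d\times\A\times\cP\to\R$ and $G:\T^d\times\cP\to\R$. The following conditions hold throughout.

\begin{assum}
\label{assum}
{\rm (i)} $\A$ is compact and convex, $\kappa_0I\le a\le\kappa_1I$ on $\Sigma$ for some $\kappa_1\ge\kappa_0>0$, and $a\mapsto\A_a$ is continuous on $\Sigma$ in the Hausdorff distance.

\noindent{\rm (ii)} $L$ and $G$ are Lipschitz continuous, $L$ is convex in $\alpha$, and $G(\cdot,m)\in C^3(\T^d)$ for each $m$.
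\end{assum}

Condition (i) covers product sets, where drift and volatility are chosen separately, and graphs of affine maps, where one action determines both. Drift control is the case in which $\Sigma$ is a single point.

A \emph{controlled system} consists of a filtered probability space $(\Omega,(\cF_t),\PP)$, independent $(\cF_t)$-Brownian motions $B^1,\dots,B^N$, i.i.d.\ $\cF_0$-measurable $X^i_0$ with law $m_0$, and progressively measurable $\A$-valued processes $\alpha^i=(\beta^i,a^i)$. The states and costs are
\[
dX^i_t=\beta^i_t\,dt+(a^i_t)^{1/2}dB^i_t,\qquad
J^i:=\E\Big[\int_0^TL(X^i_t,\alpha^i_t,m^N_t)\,dt+G(X^i_T,m^N_T)\Big],
\]
where $m^N_t:=m^N_{\bX_t}$.

\begin{defn}
\label{defn-nash}
A \emph{Markovian profile} is a family of Borel maps $\alpha^i:[0,T]\times(\T^d)^N\to\A$, $i\le N$, which are Lipschitz in $\bx$ uniformly in $t$. The Lipschitz constant may depend on $N$. A \emph{deviation} of player $j$ is any controlled system in which $\alpha^i_t=\alpha^i(t,\bX_t)$ for all $i\ne j$. The profile is an \emph{$\e$-equilibrium} if no deviation of any player $j$ lowers $J^j$ by more than $\e$, compared with the system in which everybody follows the profile.
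\end{defn}

Thus the equilibrium strategies are Markovian and give well posed SDEs, while a deviating player may use the whole past.

A \emph{feedback} on $[t,t']$ is a Borel map $\alpha:[t,t']\times\T^d\to\A$ which is Lipschitz in $x$ uniformly in time. It is \emph{regular} if it is also H\"older-$\frac12$ in time, uniformly in $x$. We denote by $\mu^{\alpha,m}$ the flow of marginal laws of the corresponding diffusion, started from $m$ at time $t$. More generally, let $\cM_{t,t'}(m)$ be the set of continuous $\mu:[t,t']\to\cP$ with $\mu_t=m$ such that, for some Borel $\alpha:[t,t']\times\T^d\to\A$,
\begin{equation}
\label{FP}
\la\phi,\mu_r-\mu_t\ra=\int_t^r\la\cL^{\alpha(s,\cdot)}\phi,\mu_s\ra\,ds,\qquad r\in[t,t'],\ \phi\in C^\infty(\T^d).
\end{equation}
We call these flows \emph{attainable}. They are stable under restriction, concatenation and time translation. We equip $\cM_{t,t'}:=\bigcup_m\cM_{t,t'}(m)$ with the uniform distance.

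\begin{lem}
\label{lem-flow}
{\rm (i)} $\cM_{t,t'}$ is compact, and its elements satisfy $W_2(\mu_r,\mu_{r'})\le C|r-r'|^{1/2}$.

\noindent{\rm (ii)} For $\mu\in\cM_{t,t'}(m)$ and $m'\in\cP$, there is $\mu'\in\cM_{t,t'}(m')$ with $\sup_rW_2(\mu_r,\mu'_r)\le W_2(m,m')$.

\noindent{\rm (iii)} For each feedback $\alpha$, the map $m\mapsto\mu^{\alpha,m}$ is Lipschitz. For each $m$, the flows $\mu^{\alpha,m}$ are dense in $\cM_{t,t'}(m)$.

\noindent{\rm (iv)} For each feedback $\alpha$, each controlled system, each $E\in\cF_t$ and each $r\in[t,t']$,
\[
\E\big[\1_EW_2^2(m^N_r,\mu^{\alpha,m^N_t}_r)\big]\le\frac{C_\alpha}N\sum_{i=1}^N\E\Big[\1_E\int_t^{t'}|\alpha^i_s-\alpha(s,X^i_s)|^2ds\Big]+o(1).
\]
{\rm (v)} $\E[\dist(m^N,\cM_{0,T})]=o(1)$.

\noindent The terms $o(1)$ are uniform over all controlled systems, and over $E$ and $r$.
\end{lem}

The proof is given in the Appendix.

\section{The threat value}
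\label{sect-threat}

We now define the highest cost which the population can force on one player. For $\mu\in\cM_{t,t'}$ and a Lipschitz function $\phi$, let
\[
\cT^\mu_{t,t'}\phi(x):=\inf_\alpha\E\Big[\int_t^{t'}L(X_r,\alpha_r,\mu_r)\,dr+\phi(X_{t'})\Big],\qquad dX_r=\beta_rdr+a_r^{1/2}dB_r,\quad X_t=x.
\]
This is a standard control problem. Its value is the same whether the controls are adapted to the increments of $B$ or to a larger filtration in which $B$ is a Brownian motion, and it satisfies the dynamic programming principle; see \cite[Chapter IV]{FS}. For a Lipschitz function $\Phi$ on $\T^d\times\cP$, set
\[
\cS_{t,t'}\Phi(x,m):=\sup_{\mu\in\cM_{t,t'}(m)}\cT^\mu_{t,t'}\big[\Phi(\cdot,\mu_{t'})\big](x).
\]
For $p\ge1$, denote $h:=2^{-p}T$ and $T_k:=kh$, and define
\begin{equation}
\label{Pip}
\Pi^p_T:=G,\qquad \Pi^p_{T_k}:=\cS_{T_k,T_{k+1}}\Pi^p_{T_{k+1}}.
\end{equation}
In words, at each time $T_k$ the population looks at the position of the player and commits to a flow until $T_{k+1}$.

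\begin{lem}
\label{lem-threat}
There is a constant $C$, independent of $p$, such that for all grid times $t,t'$,
\begin{equation}
\label{Pireg}
|\Pi^p_t(x,m)-\Pi^p_{t'}(x',m')|\le C\big(|x-x'|+W_2(m,m')+|t-t'|^{1/2}\big).
\end{equation}
There is a function $\Pi$ on $[0,T]\times\T^d\times\cP$, satisfying the same estimate, such that $\Pi^p\le\Pi$ and $\max_k\|\Pi_{T_k}-\Pi^p_{T_k}\|_\infty\to0$ as $p\to\infty$. Moreover, $\cS_{t,T}G\le\Pi_t$ at all dyadic times $t$.
\end{lem}

We call $\Pi$ the \emph{threat value}. The proof is again in the Appendix.

\begin{rem}
Formally, $\Pi$ solves the Isaacs equation
\[
\partial_t\Pi+\min_{\alpha\in\A}\big[\cL^\alpha_x\Pi+L(x,\alpha,m)\big]+\int\max_{\alpha\in\A}\cL^\alpha_y\frac{\delta\Pi}{\delta m}(t,x,m,y)\,m(dy)=0,\qquad\Pi_T=G.
\]
We shall not use this equation. If $L=L_0(x,\alpha)+L_1(m)$ and $G=G_0(x)+G_1(m)$, then $\Pi$ is the sum of a single agent value and of $\sup_\mu[\int_t^TL_1(\mu_r)dr+G_1(\mu_T)]$. The latter is the value of a mean field control problem with volatility control, of the type studied in \cite{ZTZ}.
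\end{rem}

\section{The memory component of Markovian strategies}
\label{sect-memory}

\subsection{A motivating case}

This subsection is heuristic. Take $d=1$, no drift, and $\Sigma=[\frac12,\frac32]$. If the players could see the past, they would read $a^j$ from the quadratic variation of $X^j$, and could punish player $j$ whenever it differs from an agreed value. To imitate this with Markovian strategies, they must keep a record in their current positions.

Let $\omega$ be a large integer and $\varsigma\in\{-1,1\}$. A player who uses the variance $a=1-\frac\varsigma2\cos(2\pi\omega x)$ lingers where $a$ is small. After a time of order $\omega^{-2}$, the phase $\omega X$ has a density nearly proportional to $1/a$, so the mean of $\cos(2\pi\omega X)$ has the sign of $\varsigma$. If $n$ players do this, the average of $\cos(2\pi\omega X^i)$ has the sign of $\varsigma$ with probability $1-e^{-cn}$. Now let them choose $\varsigma$ as the current sign of this average. The rule is Markovian, and it stores one bit for a time of order $\omega^{-2}e^{cn}$. The bit can be overwritten in a time of order $\omega^{-2}$, and one player alone cannot flip it. A bounded drift could not play this role, since it changes the density of the phase only by $O(1/\omega)$.

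Keeping the record is costly. We shall therefore pass the duty around, so that each player serves for a vanishing fraction of the time.

\subsection{The memory component in the general case}

Let $n:=\lfloor N^{1/4}\rfloor$ and $Q:=\lfloor N/n^2\rfloor$. Fix disjoint \emph{teams} $\cG_0,\dots,\cG_{Q-1}\subset\{1,\dots,N\}$, each made of $n$ disjoint \emph{cells} $\cG_{\ell,1},\dots,\cG_{\ell,n}$ of $n$ players. Extend the index $\ell$ periodically to $\Z$, and set $\cE_\ell:=\cG_{\ell-1}\cup\cG_\ell$.

\begin{defn}
\label{defn-auto}
Let $K\ge1$ be an integer and $\rho:=N^{-K}$. Let $[\bx]$ be obtained from $\bx$ by rounding every coordinate down to a multiple of $\rho$. An \emph{automaton of order $K$} consists of:
\begin{itemize}
\item a number of periods $\ell_N$ with $N\le\ell_N\le N^K$, which defines $\Delta:=T/\ell_N$ and $t_\ell:=\ell\Delta$;
\item an initial state $s_0\in\{-1,1\}^n$, and arbitrary transition maps $\Phi_\ell$ with values in $\{-1,1\}^n$;
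\item for each $s\in\{-1,1\}^n$, a Markovian profile $(\alpha^i(t,s,\bx))_{i\le N}$, called the instruction.
\end{itemize}
Its states along a path $\bX$ are $s_\ell:=\Phi_\ell(s_{\ell-1},[\bX_{t_\ell}])$, $1\le\ell<\ell_N$.
\end{defn}

We say that the players in $\cE_\ell$ are \emph{excused} during $[t_\ell,t_{\ell+1})$. At most $2\sqrt N$ players are excused at any time, and each player is excused for a total time of at most $2T/Q+2\Delta\le CN^{-1/2}$.

\begin{thm}
\label{thm-memory}
Assume that $\Sigma$ is not a single point, and fix $K$. For all large $N$ and every automaton of order $K$, there is a Markovian profile $(\alpha^i(t,\bx))_{i\le N}$ with the following property. Under any deviation of any one player, with probability at least $1-1/N$,
\begin{equation}
\label{faithful}
\alpha^i(t,\bX_t)=\alpha^i(t,s_\ell,\bX_t)\qquad\text{for all }0\le\ell<\ell_N,\ t\in[t_\ell,t_{\ell+1}),\ i\notin\cE_\ell.
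\end{equation}
\end{thm}

The proof is given in Section \ref{sect-store}.

\section{Limits of Markovian equilibria}
\label{sect-main}

Let $\bar\alpha=(\bar\beta,\bar a)$ be a regular feedback on $[0,T]$ and $\bar m:=\mu^{\bar\alpha,m_0}$. By uniform ellipticity, $\bar m_t$ has full support for $t>0$. By Schauder theory, the linear equation
\[
\partial_t\bar u+\cL^{\bar\alpha(t,x)}\bar u+L(x,\bar\alpha(t,x),\bar m_t)=0,\qquad\bar u(T,\cdot)=G(\cdot,\bar m_T),
\]
has a solution $\bar u\in C^{1,2}([0,T]\times\T^d)$. It is the cost to go of a player who follows $\bar\alpha$. Denote
\[
\bar J:=\la\bar u(0,\cdot),m_0\ra,\qquad\Psi(t,x,\alpha):=\partial_t\bar u(t,x)+\cL^\alpha\bar u(t,x)+L(x,\alpha,\bar m_t).
\]
Then $\Psi$ is continuous, convex in $\alpha$, and zero at $\alpha=\bar\alpha(t,x)$. The feedback $\bar\alpha$ is a \emph{mean field equilibrium} if $\Psi\ge0$ on $[0,T]\times\T^d\times\A$. By It\^o's formula, in any controlled system the process
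\begin{equation}
\label{Ito}
\bar u(t,X^j_t)+\int_0^t\big[L(X^j_r,\alpha^j_r,\bar m_r)-\Psi(r,X^j_r,\alpha^j_r)\big]dr\quad\text{is a martingale.}
\end{equation}

\begin{defn}
We say that $\bar\alpha$ is a \emph{Nash limit} if there are $\e_N\to0$ and Markovian $\e_N$-equilibria $(\alpha^{N,i})_{i\le N}$ along which
\begin{equation}
\label{conv}
\frac1N\sum_{i=1}^N\E\int_0^T|\alpha^{N,i}(t,\bX_t)-\bar\alpha(t,X^i_t)|^2dt\longrightarrow0.
\end{equation}
\end{defn}

By Lemma \ref{lem-flow} (iii) and (iv), \eqref{conv} implies that $\sup_t\E[W_2(m^N_t,\bar m_t)]\to0$. Here is our main result.

\begin{thm}
\label{thm-main}
Let Assumption \ref{assum} hold, and assume that $\Sigma$ is not a single point. A regular feedback $\bar\alpha$ is a Nash limit if and only if, for all $(t,x)\in[0,T]\times\T^d$,
\begin{align}
&\Psi\big(t,x,(\beta,\bar a(t,x))\big)\ge0\quad\text{for all }\beta\in\A_{\bar a(t,x)};\label{IC}\\
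&\bar u(t,x)\le\Pi_t(x,\bar m_t).\label{IR}
\end{align}
In this case the equilibria can be chosen so that $\max_i|J^i-\bar J|\to0$.
\end{thm}

\begin{rem}
\label{rem-main}
(i) Condition \eqref{IC} says that $\bar\beta$ is a mean field equilibrium of the drift control game in which the volatility is prescribed to be $\bar a$. It is void when each $\A_a$ is a single point. Condition \eqref{IR} is individual rationality.

\noindent(ii) A mean field equilibrium satisfies both conditions. Indeed, in that case $\bar u(t,\cdot)=\cT^{\bar m}_{t,T}[G(\cdot,\bar m_T)]\le\cS_{t,T}G(\cdot,\bar m_t)$, and Lemma \ref{lem-threat} applies.

\noindent(iii) The proof of necessity does not use the assumption on $\Sigma$. If $\Sigma$ is a single point, \eqref{IC} says that $\bar\alpha$ is a mean field equilibrium, in agreement with \cite{L20}.
\end{rem}

We prove necessity now, and sufficiency in Sections \ref{sect-store} and \ref{sect-monitor}.

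\begin{proof}[Proof of Theorem \ref{thm-main}: necessity]
Let the $\e_N$-equilibria satisfy \eqref{conv}. Choose a player $j=j_N$ whose term in \eqref{conv} is at most the average. By Gronwall's lemma, the law of $X^j_t$ converges to $\bar m_t$. By \eqref{Ito}, for every $t$ and $E\in\cF_t$,
\begin{equation}
\label{eqcost}
\E\Big[\1_E\Big(\int_t^TL(X^j_r,\alpha^j_r,m^N_r)\,dr+G(X^j_T,m^N_T)\Big)\Big]=\E\big[\1_E\bar u(t,X^j_t)\big]+o(1).
\end{equation}
In particular $J^j\to\bar J$.

\smallskip
{\it Step 1.} Suppose that \eqref{IC} fails at some point, for some drift $\beta_*$. Let $\pi(a)$ be the projection of $\beta_*$ on the convex set $\A_a$. It is continuous in $a$ by Assumption \ref{assum} (i). Hence there are a nonempty open set $O\subset(0,T)\times\T^d$ and $c>0$ such that $\Psi(t,x,(\pi(\bar a),\bar a))\le-c$ on $O$, where $\bar a=\bar a(t,x)$.

Let player $j$ keep her volatility $a^{N,j}(t,\bX_t)$, and replace her drift by $\pi(a^{N,j}(t,\bX_t))$ whenever $(t,X^j_t)\in O$. This deviation is realized by a Girsanov change of measure from $\PP$ to some $\QQ$, acting on $B^j$ only, with an integrand bounded independently of $N$. So $d\QQ/d\PP$ and $d\PP/d\QQ$ have bounded second moments. Consequently $W_2(m^N_t,\bar m_t)$ and $\alpha^{N,j}(t,\bX_t)-\bar\alpha(t,X^j_t)$ still tend to $0$ in $dt\otimes\QQ$-measure, and $W_2(m^N_T,\bar m_T)\to0$ in $\QQ$-probability. With $Z:=\int_0^T\1_O(t,X^j_t)dt$, \eqref{Ito} shows that the cost of the deviation is at most $\bar J-c\,\E^\QQ[Z]+o(1)$. On the other hand, $\E^\PP[Z]\le C(\E^\QQ[Z])^{1/2}$, and $\liminf_N\E^\PP[Z]>0$ because $\bar m_t$ has full support. This contradicts $\e_N\to0$.

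\smallskip
{\it Step 2.} To prove \eqref{IR}, we let player $j$ respond to the population with a delay of one step. Fix $p$, $1\le k<2^p$ and $\e>0$. Take a finite $\e$-net of the compact set $\T^d\times\cM_{0,h}$. Let $E\in\cF_{T_k}$. Player $j$ follows the profile until $T_k$, and also afterwards on $E^c$. On $E$ she acts as follows at each time $T_l$, $k\le l<2^p$. She picks the point $(y,\mu)$ of the net nearest to
\[
\big(X^j_{T_l},\,(m^N_{T_{l-1}+r})_{r\in[0,h]}\big),
\]
and we denote their distance by $d_l$. She translates $\mu$ in time to $[T_l,T_{l+1}]$. On this interval she uses a control, adapted to the increments of $B^j$, which is $\e$-optimal for $\cT^\mu_{T_l,T_{l+1}}[\Pi^p_{T_{l+1}}(\cdot,\mu_{T_{l+1}})](y)$. By \eqref{Pip} this value is at most $\Pi^p_{T_l}(y,\mu_{T_l})$. Her trajectory is a translate of the one started at $y$, so \eqref{Pireg} gives, on $E$,
\[
\E\Big[\int_{T_l}^{T_{l+1}}L(X^j_r,\alpha^j_r,m^N_{r-h})\,dr+\Pi^p_{T_{l+1}}(X^j_{T_{l+1}},m^N_{T_l})\,\Big|\,\cF_{T_l}\Big]\le\Pi^p_{T_l}(X^j_{T_l},m^N_{T_{l-1}})+\e+Cd_l.
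\]
By Lemma \ref{lem-flow} (i) and (v), we have $\E[\1_Ed_l]\le\e+o(1)$ and $\sup_rW_2(m^N_r,m^N_{r-h})\le C\sqrt h+o(1)$, the last $o(1)$ in $\mathbb L^1$. Summing over $l$, her expected cost on $E$ after time $T_k$ is at most
\[
\E\Big[\1_E\big(\Pi^p_{T_k}(X^j_{T_k},\bar m_{T_{k-1}})+C_1\sqrt h\big)\Big]+C2^p\e+o(1),
\]
where $C_1$ does not depend on $p$. Set $g:=\bar u(T_k,\cdot)-\Pi^p_{T_k}(\cdot,\bar m_{T_{k-1}})-C_1\sqrt h$ and $E:=\{g(X^j_{T_k})>0\}$. Comparing with \eqref{eqcost}, we get $\E[g^+(X^j_{T_k})]\le\e_N+C2^p\e+o(1)$. Let $N\to\infty$ and then $\e\to0$. This gives $\la g^+,\bar m_{T_k}\ra=0$, hence $g\le0$ everywhere. Letting $p\to\infty$, we obtain \eqref{IR} from Lemma \ref{lem-threat}.
\end{proof}

\section{Connection with mean field games and mean field control}
\label{sect-MFC}

\subsection{Games with a well behaved mean field equilibrium}

We first show that well-posedness of the mean field game does not pin down the limit. Suppose that there are a Lipschitz map $\alpha^*:[0,T]\times\T^d\times\cP\to\A$ and a continuous function $U$ with the following property. From each $(t,m)$, the McKean-Vlasov dynamics driven by $\alpha^*$ is a mean field equilibrium, with value $U(t,\cdot,m)$. This is what a sufficiently regular solution of the master equation provides. As in Remark \ref{rem-main} (ii), $U\le\Pi$. The inequality is strict wherever the population is able to hurt a player.

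\begin{cor}
In this setting, assume that $\A$ is not a single point and that each $\A_a$ is a single point. If $U(0,x,m_0)<\Pi_0(x,m_0)$ for all $x$, then there is $\tau>0$ such that \emph{every} regular feedback coincides on $[0,\tau]$ with a Nash limit.
\end{cor}

\begin{proof}
Let $\chi:[0,T]\to[0,1]$ be smooth, equal to $1$ on $[0,\tau]$ and to $0$ on $[2\tau,T]$. Given a regular feedback $\alpha$, solve the McKean-Vlasov equation associated with
\[
\bar\alpha(t,x):=\chi(t)\alpha(t,x)+(1-\chi(t))\alpha^*(t,x,\bar m_t).
\]
Then $\bar\alpha$ is regular and \eqref{IC} is void. For $t\ge2\tau$ we have $\bar u(t,x)=U(t,x,\bar m_t)\le\Pi_t(x,\bar m_t)$. For $t\le2\tau$, the two sides of \eqref{IR} converge to $U(0,x,m_0)$ and $\Pi_0(x,m_0)$ as $\tau\to0$. The convergence is uniform in $(t,x,\alpha)$ because $\A$ is bounded. So \eqref{IR} holds for small $\tau$.
\end{proof}

\subsection{The social optimum as a limit of Nash equilibria}

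Let $d=1$, $T=1$, let $m_0$ be the Lebesgue measure, and let $\phi(x):=\cos2\pi x$. For $|\eta|\le\frac13$ and $0<\lambda\le\frac14$, consider the game
\begin{equation}
\label{example}
dX^i_t=\beta^i_t\,dt+\sqrt{1+\eta\beta^i_t}\,dB^i_t,\quad|\beta^i_t|\le1,\qquad J^i=\E\Big[\frac12\int_0^1|\beta^i_t|^2dt+\lambda\la\phi,m^N_1\ra\Big].
\end{equation}
The coupling is smooth, and it is monotone in the sense of \cite{LL} since it does not depend on the player's own state. The best response to any flow of measures, random or not, is $\beta=0$. So the mean field equilibrium is unique, also in the weak sense, and has cost $0$. Approximate open loop equilibria converge to it, because a player changes $\la\phi,m^N_1\ra$ by at most $2/N$. If $\eta=0$, approximate closed loop equilibria converge to it too, by \cite{L20}. The associated mean field control problem has value
\[
V:=\inf_\beta\E\Big[\frac12\int_0^1|\beta_t|^2dt+\lambda\phi(X_1)\Big],\qquad dX_t=\beta_tdt+\sqrt{1+\eta\beta_t}\,dB_t,\quad X_0\sim m_0 .
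\]

\begin{prop}
\label{prop-example}
Let $0<|\eta|\le\frac13$.

\noindent{\rm (i)} Every regular feedback with $|\bar\beta|\le\frac14\sqrt\lambda$ is a Nash limit of \eqref{example}.

\noindent{\rm (ii)} There is $\lambda_0>0$, independent of $\eta$, such that for $\lambda\le\lambda_0$ the optimal feedback of the mean field control problem is a Nash limit. Along the corresponding equilibria, all the costs $J^i$ converge to $V<0$.
\end{prop}

\begin{proof}
(i) Here $\A=\{(\beta,1+\eta\beta):|\beta|\le1\}$, so we only need to check \eqref{IR}. We have
\[
\cL^\alpha\phi=-2\pi^2\phi+A\beta\psi,\qquad\psi(x):=\cos(2\pi x+\theta_0),
\]
for a constant $\theta_0$ and $A:=2\pi\sqrt{1+\pi^2\eta^2}$. The function $g:=2\psi^2-1=\cos(4\pi x+2\theta_0)$ satisfies $|\cL^\alpha g+8\pi^2g|\le4\pi+8\pi^2|\eta|$. Hence every $\mu\in\cM_{0,1}(m_0)$ satisfies $|\la g,\mu_r\ra|\le\frac1{2\pi}+|\eta|\le\frac12$, and therefore $\la\psi^2,\mu_r\ra\ge\frac14$.

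Let $\mu$ follow $\bar m$ until time $t$ and the feedback $\beta=\psi$ afterwards. Since $|\bar\beta|\le\frac18$, the function $z_r:=\la\phi,\mu_r-\bar m_r\ra$ satisfies $z_t=0$ and $\dot z\ge-2\pi^2z+A/8$. Thus
\[
z_1\ge\frac{1-e^{-2\pi^2(1-t)}}{8\pi}\ge\frac{1-t}{26}.
\]
Since $L\ge0$, Lemma \ref{lem-threat} gives, for dyadic $t$,
\[
\Pi_t(x,\bar m_t)\ge\lambda\la\phi,\mu_1\ra\ge\lambda\la\phi,\bar m_1\ra+\frac{\lambda(1-t)}{32}\ge\bar u(t,x).
\]
By continuity, \eqref{IR} holds for all $t$.

(ii) By Schauder theory and the implicit function theorem, for small $\lambda$ the equation
\[
\partial_tv+\tfrac12v_{xx}-\tfrac12\big(v_x+\tfrac\eta2v_{xx}\big)^2=0,\qquad v(1,\cdot)=\lambda\phi,
\]
has a solution whose norm in the parabolic H\"older space of order $4+\frac12$ is at most $C\lambda$, uniformly in $\eta$. So $\beta^*:=-(v_x+\frac\eta2v_{xx})$ is regular, and $|\beta^*|\le C\lambda\le\frac14\sqrt\lambda$ for small $\lambda$. By It\^o's formula, the cost of any control is $\la v(0,\cdot),m_0\ra+\frac12\E\int_0^1|\beta_t-\beta^*(t,X_t)|^2dt$. Thus $\beta^*$ is optimal. Since $\beta^*\not\equiv0$ and the zero control has cost $0$, we have $V<0$. We conclude by (i) and Theorem \ref{thm-main}.
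\end{proof}

In (ii) the limit flow satisfies $\la\phi,\bar m_1\ra<0$, so it differs from the mean field equilibrium, which is the constant flow $m_0$. Note also that the ball in (i) does not shrink as $\eta\to0$. The set of closed loop limits is therefore discontinuous at the drift control model.

\section{The sufficiency result: storing the memory}
\label{sect-store}

In this section we prove Theorem \ref{thm-memory}. We first show how to write one bit. We then show that the rounded positions stay constant while bits are being written.

\subsection{Two estimates}

Choose $\alpha_0=(\beta_0,a_0)$ and $\alpha_1=(\beta_1,a_1)$ in $\A$ with $a_0\ne a_1$. There is $e\in\Z^d$ with $e\cdot(a_1-a_0)e\ne0$, and after relabeling we may assume that this number is positive. For an integer $\omega$ and $\varsigma\in\{-1,1\}$, define the $\A$-valued feedback
\begin{equation}
\label{clerk}
\alpha^\varsigma(x):=\frac{\alpha_0+\alpha_1}2-\varsigma\,\frac{\alpha_1-\alpha_0}2\,\xi(x),\qquad\xi(x):=\cos(2\pi\omega\,e\cdot x).
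\end{equation}

\begin{lem}
\label{lem-bit}
There are $c_0,r_0>0$ such that, for all large $\omega$, the diffusion $Y$ with feedback $\alpha^\varsigma$ and any starting point satisfies $\varsigma\,\E[\xi(Y_t)]\ge3c_0$ for all $t\ge r_0\omega^{-2}$.
\end{lem}

\begin{proof}
The process $\Theta_r:=\omega\,e\cdot Y_{r\omega^{-2}}$ is a diffusion on the circle. Its drift is $O(1/\omega)$, and its variance is $c_1-\varsigma c_2\cos2\pi\Theta$, where $c_1:=\frac12e\cdot(a_0+a_1)e$ and $c_2:=\frac12e\cdot(a_1-a_0)e$ satisfy $c_1>c_2>0$.

The same diffusion without drift does not depend on $\omega$. It is uniformly ergodic, with invariant density proportional to $(c_1-\varsigma c_2\cos2\pi\theta)^{-1}$. Pairing $\theta$ with $\theta+\frac12$, we see that the invariant mean of $\varsigma\cos2\pi\theta$ is positive and independent of $\varsigma$. Call it $4c_0$. Choose $r_0$ such that, without drift, the mean at time $r_0$ is at least $\frac72c_0$ from every starting point. By Girsanov's theorem the drift changes this mean by $O(1/\omega)$. For $r\ge r_0$, apply the Markov property at time $r-r_0$.
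\end{proof}

\begin{lem}
\label{lem-ball}
Let $Z$ be a real It\^o process with bounded drift and with variance rate in $[\kappa_0,\kappa_1]$. Set $\kappa:=\kappa_0/\kappa_1$. Then for $0<\delta\le t\wedge1$ and $0<\rho\le1$,
\[
\PP\big(\dist(Z_t,\rho\Z)\le\delta\big)\le C\rho^{-1}\delta^{\kappa/2}.
\]
\end{lem}

\begin{proof}
We condition on $\cF_{t-\delta}$. Let $\tilde Z$ be obtained from $Z$ by removing the drift on $[t-\delta,t]$, so that $|\tilde Z_t-Z_t|\le C\delta$. For $a\in[\kappa_0,\kappa_1]$, the function $v(s,y):=s^{-\kappa/2}\exp(-y^2/(2\kappa_1s))$ satisfies
\[
-\partial_sv+\frac a2\partial_{yy}v=v\Big[\frac{\kappa-a/\kappa_1}{2s}+\frac{y^2}{2\kappa_1s^2}\Big(\frac a{\kappa_1}-1\Big)\Big]\le0.
\]
Thus for each $z$ the process $v(\delta^2+t-r,\tilde Z_r-z)$ is a supermartingale on $[t-\delta,t]$. Its initial value is at most $\delta^{-\kappa/2}$, and its final value is at least $c\delta^{-\kappa}$ on $\{|Z_t-z|\le\delta\}$. So this event has conditional probability at most $C\delta^{\kappa/2}$. Sum over the at most $5/\rho$ points $z\in\rho\Z$ within distance $2$ of $Z_{t-\delta}$, and use $\PP(|Z_t-Z_{t-\delta}|>1)\le C\delta$.
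\end{proof}

\subsection{Proof of Theorem \ref{thm-memory}}

{\it Step 1: the profile.} Choose $K'>K$ with $K'\kappa/2\ge2K+3$, and set
\[
\delta:=N^{-K'},\qquad\tau:=\delta^2/N,\qquad\omega:=\big\lceil\sqrt{r_0/\tau}\,\big\rceil.
\]
For large $N$ we have $\tau<\delta<\Delta$, and $\omega$ is bounded by a power of $N$. We say that team $\ell$ \emph{displays} $s\in\{-1,1\}^n$ at $\bx$ if
\[
\frac{s(b)}n\sum_{i\in\cG_{\ell,b}}\xi(x^i)\ge c_0\qquad\text{for all }b=1,\dots,n.
\]
We say that team $\ell$ \emph{writes} $s$ if each $i\in\cG_{\ell,b}$ plays $\alpha^{s(b)}(x^i)$. We call $\bx$ \emph{clear} if all its coordinates are at distance at least $\delta/2$ from $\rho\Z$. The rules are as follows.
\begin{itemize}
\item On $[0,\tau)$, team $0$ writes $s_0$.
\item On $[t_\ell,t_\ell+\tau)$ with $\ell\ge1$, suppose that $\bx$ is clear and team $\ell-1$ displays $s'$. Then team $\ell-1$ writes $s'$ and team $\ell$ writes $s:=\Phi_\ell(s',[\bx])$.
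\item On $[t_\ell+\tau,t_{\ell+1})$, if team $\ell$ displays $s$, then it writes $s$.
\end{itemize}
In each case all other players follow the instruction for $s$, where $s=s_0$ in the first case.

On each of these finitely many time intervals, the rules prescribe finitely many Markovian profiles on pairwise disjoint compact subsets of $(\T^d)^N$. Take a smooth partition of unity, each member of which equals $1$ on one of these sets, and form the corresponding convex combination. Since $\A$ is convex, this is a Markovian profile which obeys the rules.

\smallskip
{\it Step 2: a good event.} Fix a deviation of player $j$, and let $s_\ell$ be the states of the automaton along $\bX$. Note that $s_\ell$ is $\cF_{t_\ell}$-measurable. For $i\in\cG_{\ell,b}$, let $Y^{\ell,i}$ be the diffusion with feedback $\alpha^{s_\ell(b)}$, driven by $B^i$ and started from $X^i_{t_\ell}$ at time $t_\ell$. All time intervals below are intersected with $[0,T]$. Let $\Omega_N$ be the event on which:
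\begin{itemize}
\item[(a)] for $1\le\ell<\ell_N$, every coordinate of $\bX_{t_\ell}$ is at distance at least $\delta$ from $\rho\Z$, and moves by less than $\delta/2$ during $[t_\ell,t_\ell+\tau]$;
\item[(b)] for all $\ell$, $b$ and $t\in[t_\ell+\tau,t_{\ell+1}+\tau]$, we have $\frac{s_\ell(b)}n\sum_{i\in\cG_{\ell,b}}\xi(Y^{\ell,i}_t)\ge\frac32c_0$.
\end{itemize}
Lemma \ref{lem-ball} applies to each coordinate of each player, including player $j$. So the first part of (a) fails with probability at most $CN\ell_N\rho^{-1}\delta^{\kappa/2}\le CN^{-2}$. By the exponential martingale inequality, the second part fails with probability at most $CN\ell_Ne^{-cN}$.

Given $\cF_{t_\ell}$, the processes $Y^{\ell,i}$ are independent. By Lemma \ref{lem-bit} and Hoeffding's inequality, at a fixed time $t\ge t_\ell+\tau$ the average in (b) is at least $2c_0$, except with probability $e^{-nc_0^2/2}$. Apply this on a time grid of mesh $(N\omega^2)^{-1}$. Between two consecutive grid times, each $\xi(Y^{\ell,i})$ moves by less than $c_0/2$, except with probability $Ce^{-cN}$. The number of events involved is bounded by a power of $N$, whereas $n=\lfloor N^{1/4}\rfloor$. Hence $\PP(\Omega_N)\ge1-1/N$ for large $N$, uniformly over the deviations.

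\smallskip
{\it Step 3: the memory is correct on $\Omega_N$.} We show by induction that team $\ell$ displays $s_\ell$ at $\bX_t$ for all $t\in[t_\ell+\tau,t_{\ell+1}+\tau]$.

First, during $[t_\ell,t_\ell+\tau)$ the rules tell team $\ell$ to write $s_\ell$. For $\ell=0$ this is the first rule. For $\ell\ge1$, team $\ell-1$ displays $s_{\ell-1}$ by the induction hypothesis, while (a) shows that $\bX_t$ is clear and $[\bX_t]=[\bX_{t_\ell}]$.

Next, on $[t_\ell+\tau,t_{\ell+1}+\tau)$ the rules tell team $\ell$ to write $s_\ell$ as long as it displays $s_\ell$. After $t_{\ell+1}$ this uses (a) once more. By pathwise uniqueness, $X^i=Y^{\ell,i}$ for $i\in\cG_\ell\setminus\{j\}$ from time $t_\ell$ up to the first time $\zeta\ge t_\ell+\tau$ at which the display fails, or up to $t_{\ell+1}+\tau$ if this comes earlier. Player $j$ changes a cell average by at most $2/n$. By (b), all the signed averages of team $\ell$ are therefore at least $\frac32c_0-\frac2n>c_0$ from time $t_\ell+\tau$ up to and including that time. By continuity, $\zeta$ cannot lie in $[t_\ell+\tau,t_{\ell+1}+\tau]$. This completes the induction.

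It follows that on $\Omega_N$ the state $s$ used in the rules equals $s_\ell$ throughout $[t_\ell,t_{\ell+1})$. This is \eqref{faithful}.\qed

\section{The sufficiency result: Proof of Theorem \ref{thm-main}}
\label{sect-monitor}

Assume \eqref{IC} and \eqref{IR}, and fix $\e>0$. In this section the constants and the terms $o(1)$ may depend on $\e$.

\subsection{Reducing a deviation to one number}

The next lemma bounds the gain from a deviation by a quantity which is linear in the volatility.

\begin{lem}
\label{lem-Gamma}
There are finitely many $f_\nu\in C^\infty(\T^d)$ and $\gamma_\nu\in C^\infty([0,T])$ such that the matrix $\Gamma(t,x):=\sum_\nu\gamma_\nu(t)\,Df_\nu(x)\otimes Df_\nu(x)$ satisfies
\begin{equation}
\label{Gamma}
\Psi(t,x,\alpha)\ge\Gamma(t,x):\big(a-\bar a(t,x)\big)-\e\qquad\text{for all }t,\ x\text{ and }\alpha=(\beta,a)\in\A.
\end{equation}
\end{lem}

\begin{proof}
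Fix $(t,x)$. Since $\Psi$ is convex and continuous on the compact convex set $\A$, the minimax theorem and \eqref{IC} give
\[
\sup_{M\in\Sd}\min_{\alpha\in\A}\big[\Psi(t,x,\alpha)-M:(a-\bar a(t,x))\big]=\min_{\beta\in\A_{\bar a(t,x)}}\Psi\big(t,x,(\beta,\bar a(t,x))\big)=0.
\]
So some constant matrix satisfies \eqref{Gamma} with strict inequality at $(t,x)$, and hence in a neighborhood. The inequality is stable under convex combinations. By a partition of unity of product form, it is satisfied by a finite sum of terms $\gamma(t)M(x)$ with $\gamma$ and $M$ smooth.

It remains to show that every smooth $M:\T^d\to\Sd$ lies in the linear span of the fields $Df\otimes Df$. By polarization, this span contains the symmetrized products $Df\odot Dg$. It is stable under multiplication by any smooth function $\chi$, because
\[
2\chi\,Df\odot Dg=D(\chi f)\odot Dg+Df\odot D(\chi g)-D\chi\odot D(fg).
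\]
We conclude by taking for $f$ and $g$ functions which agree locally with the coordinates, and using a partition of unity.
\end{proof}

Let $C_\Gamma$ be a bound for $|\Gamma:(a-a')|$ over $a,a'\in\Sigma$. Fix $p$ so large that $h=2^{-p}T$ satisfies
\begin{equation}
\label{choicep}
C_\Gamma h\le\e\qquad\text{and}\qquad\Pi^p_{T_k}\ge\Pi_{T_k}-\e\quad\text{for all }k.
\end{equation}
We shall use an automaton of order $K=20$, with $\Delta:=hN^{-10}$ and $\rho=N^{-20}$. Each $T_k$ is then one of the times $t_\ell$. For each player $i$, define
\[
D^i_t:=\sum_{\ell\ge1}\1_{\{i\notin\cE_\ell\}}\int_{t_\ell\wedge t}^{t_{\ell+1}\wedge t}\Gamma(r,X^i_r):\big(a^i_r-\bar a(r,X^i_r)\big)dr.
\]
This vanishes if player $i$ follows $\bar\alpha$ whenever she is not excused. If only player $j$ deviates, then the two sums $\sum_iD^i$ and $\sum_ii\,D^i$ determine $D^j$, and also $j$ when $D^j\ne0$. We estimate them by two counters. For $w\in\{0,1\}$ and $\ell\ge1$, let
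\[
F^w_{\ell,\nu}(\bx):=\sum_{i\notin\cE_\ell}i^{w/2}f_\nu(x^i).
\]
Set $\hat D^w_1:=0$ and
\begin{equation}
\label{counter}
\begin{aligned}
\hat D^w_{\ell+1}:=\hat D^w_\ell&+\sum_\nu\gamma_\nu(t_\ell)\,\big|F^w_{\ell,\nu}([\bX_{t_{\ell+1}}])-F^w_{\ell,\nu}([\bX_{t_\ell}])\big|^2\\
&-\Delta\sum_{i\notin\cE_\ell}i^w\,(\Gamma:\bar a)\big(t_\ell,[X^i_{t_{\ell+1}}]\big).
\end{aligned}
\end{equation}
Here the values $F^w_{\ell,\nu}([\bX_{t_\ell}])$, and the result of each update, are rounded to multiples of $\rho$. The update at time $t_{\ell+1}$ needs only the current reading $[\bX_{t_{\ell+1}}]$ and a fixed number of stored quantities. These are multiples of $\rho$ bounded by $CN^{13}$, so they occupy $O(\log N)$ bits.

\begin{lem}
\label{lem-counter}
For every controlled system and $w\in\{0,1\}$,
\[
\E\Big[\max_{\ell\ge1}\Big|\hat D^w_\ell-\sum_{i=1}^Ni^wD^i_{t_\ell}\Big|\Big]\le CN^{-5/2}.
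\]
\end{lem}

\begin{proof}
Since $|F^w_{\ell,\nu}|\le CN^{3/2}$, rounding changes each update by at most $CN^3\rho$. The total rounding error is at most $CN^3\rho/\Delta\le CN^{-7}$, so we may ignore it.

On $[t_\ell,t_{\ell+1}]$, let $F_t:=F^w_{\ell,\nu}(\bX_t)-F^w_{\ell,\nu}(\bX_{t_\ell})$. Its drift is bounded by $CN^{3/2}$. Since the $B^i$ are independent,
\[
d\la F\ra_t=\sum_{i\notin\cE_\ell}i^w\,(Df_\nu\otimes Df_\nu)(X^i_t):a^i_t\,dt\le CN^2dt.
\]
Hence $\E[F_t^2]\le CN^2\Delta$, and $F_{t_{\ell+1}}^2=\la F\ra_{t_{\ell+1}}+2\int_{t_\ell}^{t_{\ell+1}}F_t\,dF_t$. Multiply by $\gamma_\nu(t_\ell)$ and sum over $\nu$ and $\ell$. By Doob's inequality, the martingale part of the integrals contributes at most $CN^2\sqrt\Delta$ to the expected maximum. Their drift part contributes at most $CN^{5/2}\sqrt\Delta$. The brackets give the integrals of $i^w\,\Gamma:a^i$, and the last sum in \eqref{counter} gives those of $i^w\,\Gamma:\bar a$. In both cases, freezing the arguments costs at most $CN^2\sqrt\Delta$ in $\mathbb L^1$, because $\Gamma$ and $\bar a$ are Lipschitz in $x$ and H\"older-$\frac12$ in $t$. Finally, $\sqrt\Delta\le CN^{-5}$.
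\end{proof}

\subsection{The equilibrium}

{\it Step 1: the punishments.} For a feedback $\alpha$ on $[T_k,T_{k+1}]$, denote
\[
P_k^\alpha(x,m):=\cT^\mu_{T_k,T_{k+1}}\big[\Pi^p_{T_{k+1}}(\cdot,\mu_{T_{k+1}})\big](x),\qquad\mu:=\mu^{\alpha,m}.
\]
By Lemma \ref{lem-flow} (iii), $P^\alpha_k$ is continuous and $\sup_\alpha P^\alpha_k=\Pi^p_{T_k}$. Since $\T^d\times\cP$ is compact, there is a finite set $\mathcal I_k$ of feedbacks, independent of $N$, such that
\begin{equation}
\label{punish}
\max_{\alpha\in\mathcal I_k}P^\alpha_k\ge\Pi^p_{T_k}-\e h\qquad\text{on }\T^d\times\cP.
\end{equation}

{\it Step 2: the automaton.} It updates the counters \eqref{counter}, and inspects them at the times $T_k$, $1\le k<2^p$. Let $\vartheta$ be the first of these times at which $\hat D^0\le-\e$, and $\vartheta:=T$ if there is none. Before $\vartheta$, player $i$ is instructed to play $\bar\alpha(t,x^i)$. At time $\vartheta<T$, the automaton stores the element $\hat\jmath$ of $\{1,\dots,N\}$ nearest to $\hat D^1/\hat D^0$. At each $T_k\in[\vartheta,T)$, it selects a feedback $\alpha\in\mathcal I_k$ which maximizes
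\[
P^\alpha_k\big([X^{\hat\jmath}_{T_k}],\,m^N_{[\bX_{T_k}]}\big),
\]
and instructs each player $i$ to play $\alpha(t,x^i)$ until $T_{k+1}$. All this needs $O(\log N)$ bits, which is less than $n$ for large $N$. We take the Markovian profile which Theorem \ref{thm-memory} associates with this automaton.

\smallskip
{\it Step 3: detection.} Fix any deviation of a player $j$. Let $\Omega'_N$ be the event on which \eqref{faithful} holds and both errors in Lemma \ref{lem-counter} are at most $N^{-2}$. Then $\PP(\Omega'_N)=1-o(1)$. On $\Omega'_N$ we have $D^i=0$ on $[0,\vartheta]$ for $i\ne j$. Hence
\[
|\hat D^w_\ell-j^wD^j_{t_\ell}|\le N^{-2}\qquad\text{for }t_\ell\le\vartheta,\ w=0,1.
\]
This has three consequences on $\Omega_N'$, for large $N$.
\begin{itemize}
\item If player $j$ follows the profile, then $D^j=0$ on $[0,\vartheta]$, so $\vartheta=T$.
\item If $\vartheta<T$, then $|\hat D^1/\hat D^0-j|\le(1+N)N^{-2}/\e$ at time $\vartheta$, so $\hat\jmath=j$.
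\item There was no alarm at time $\vartheta-h$. By \eqref{choicep}, $D^j_\vartheta\ge-2\e-N^{-2}$.
\end{itemize}
Player $j$ is excused for a total time $o(1)$. So the last point and \eqref{Gamma} give
\begin{equation}
\label{gain}
\E\int_0^\vartheta\Psi(t,X^j_t,\alpha^j_t)\,dt\ge-(2+T)\e-o(1).
\end{equation}

{\it Step 4: the population follows the instructions.} Let $\mu^k$ be the flow on $[T_k,T_{k+1}]$ of the feedback instructed for this interval, started from $m^N_{T_k}$. It is $\cF_{T_k}$-measurable, and the feedback takes finitely many values. On $\Omega'_N$, at any time all but $2\sqrt N+1$ players use this feedback. By Lemma \ref{lem-flow} (iv),
\begin{equation}
\label{LLN}
\max_k\sup_{r\in[T_k,T_{k+1}]}\E\big[W_2(m^N_r,\mu^k_r)\big]=o(1).
\end{equation}
On $\{\vartheta>T_k\}$ the feedback is $\bar\alpha$. By Lemma \ref{lem-flow} (iii) and induction on $k$,
\begin{equation}
\label{LLN2}
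\E\Big[\int_0^\vartheta W_2(m^N_t,\bar m_t)\,dt+W_2(m^N_\vartheta,\bar m_\vartheta)\Big]=o(1).
\end{equation}

{\it Step 5: no deviation pays.} On $\{\vartheta\le T_k\}$, let $\alpha\in\mathcal I_k$ be the selected feedback. Whatever player $j$ does, the definition of $\cT$ gives
\[
\E\Big[\int_{T_k}^{T_{k+1}}L(X^j_r,\alpha^j_r,\mu^k_r)\,dr+\Pi^p_{T_{k+1}}(X^j_{T_{k+1}},\mu^k_{T_{k+1}})\,\Big|\,\cF_{T_k}\Big]\ge P^\alpha_k(X^j_{T_k},m^N_{T_k}).
\]
If $\hat\jmath=j$, the right side is at least $\Pi^p_{T_k}(X^j_{T_k},m^N_{T_k})-\e h-o(1)$, by \eqref{punish} and the uniform continuity of the finitely many functions $P^\alpha_k$. Replace $\mu^k$ by $m^N$ using \eqref{LLN}, take expectations on $\{\vartheta\le T_k\}$, and sum over $k$. Since $\Pi^p_T=G$, we get
\begin{align*}
\E\Big[\int_\vartheta^TL(X^j_t,\alpha^j_t,m^N_t)\,dt+G(X^j_T,m^N_T)\Big]&\ge\E\big[\Pi^p_\vartheta(X^j_\vartheta,m^N_\vartheta)\big]-T\e-o(1)\\
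&\ge\E\big[\bar u(\vartheta,X^j_\vartheta)\big]-(1+T)\e-o(1).
\end{align*}
The second inequality uses \eqref{LLN2}, \eqref{choicep} and \eqref{IR}. Adding the running cost before $\vartheta$, and using \eqref{LLN2}, \eqref{Ito} and \eqref{gain}, we obtain
\[
J^j\ge\bar J+\E\int_0^\vartheta\Psi(t,X^j_t,\alpha^j_t)\,dt-(1+T)\e-o(1)\ge\bar J-(3+2T)\e-o(1).
\]

Now let everybody follow the profile. On $\Omega'_N$ we have $\vartheta=T$, and each player uses $\bar\alpha$ except while she is excused. Hence the left side of \eqref{conv} is $o(1)$, and $\max_i|J^i-\bar J|=o(1)$ by \eqref{Ito} and \eqref{LLN2}. So for all large $N$ the profile is a $(4+2T)\e$-equilibrium. Letting $\e$ tend to $0$ slowly enough with $N$ completes the proof of Theorem \ref{thm-main}.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem-flow}]
We use the following fact several times. If a flow satisfies \eqref{FP} with randomized coefficients, given by a kernel from $(s,x)$ to $\A$, then it is attainable. Indeed, we may replace the kernel by its barycenter, which lies in $\A$.

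(i) Fix $\alpha_0=(\beta_0,a_0)\in\A$, and let $g_s$ be the law on $\T^d$ of $s\beta_0+a_0^{1/2}B_s$. For $s>0$ it has a smooth positive density. If $\mu$ satisfies \eqref{FP} with coefficients $\alpha$, then $\mu*g_s$ satisfies \eqref{FP} with
\[
\alpha^s:=\frac{(\alpha\mu)*g_s}{\mu*g_s}.
\]
These coefficients take values in $\A$ and have bounded $x$-derivatives of all orders. For such coefficients \eqref{FP} has a unique solution, by duality with the backward equation. So $\mu*g_s$ is the flow of the feedback $\alpha^s$. It therefore satisfies the H\"older bound, with a constant depending only on $\A$ and $T$. Letting $s\to0$ gives the bound for $\mu$. Relative compactness follows from the Arzel\`a-Ascoli theorem. For closedness, pass to a weak limit of the measures $\delta_{\alpha(r,x)}(d\alpha')\mu_r(dx)dr$ and take barycenters.

(iii) The Lipschitz property follows by driving two solutions with the same Brownian motion. For density, use the constant control $\alpha_0$ on $[t,t+s]$ and the feedback $\alpha^s(r-s,\cdot)$ afterwards. The resulting flow starts from $m$ and equals $\mu_{r-s}*g_s$ for $r\ge t+s$. By (i) it is within $C\sqrt s$ of $\mu$.

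(ii) Suppose first that $\mu$ is the flow of a diffusion $Y$ given by a feedback. Couple $Y'_t\sim m'$ optimally with $Y_t$, independently of the driving noise, and set $Y'_r:=Y'_t+Y_r-Y_t$. The flow of $Y'$ is attainable and has the required property. The general case follows from (iii) and (i).

(iv) Let $\tilde X^i$ be the diffusion with feedback $\alpha$, driven by $B^i$ and started from $X^i_t$ at time $t$. Since $a\mapsto a^{1/2}$ is Lipschitz on $\Sigma$, Gronwall's lemma gives
\[
\E\big[\1_E|X^i_r-\tilde X^i_r|^2\big]\le C_\alpha\E\Big[\1_E\int_t^{t'}|\alpha^i_s-\alpha(s,X^i_s)|^2ds\Big].
\]
Given $\cF_t$, the $\tilde X^i_r$ are independent and the average of their laws is $\mu^{\alpha,m^N_t}_r$. So for every continuous $\phi$, the quantity $\frac1N\sum_i\phi(\tilde X^i_r)-\la\phi,\mu^{\alpha,m^N_t}_r\ra$ has second moment at most $\|\phi\|_\infty^2/N$. Since $\cP$ is compact, the corresponding distance $W_2$ tends to $0$ in $\mathbb L^2$, uniformly.

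(v) Take any sequence of controlled systems with $N\to\infty$. We have $\E[W_2^4(m^N_r,m^N_{r'})]\le C|r-r'|^2$, so the flows $m^N$ are tight. The random measures $\frac1N\sum_i\delta_{(X^i_r,\alpha^i_r)}dr$ live on a compact set and are tight too. For each smooth $\phi$, It\^o's formula gives \eqref{FP} for this pair, with randomized coefficients, up to a martingale of variance $O(1/N)$. Hence every limit law of $m^N$ is carried by $\cM_{0,T}$. (This is the usual compactness argument of mean field control; see Lacker \cite{L17}.)
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-threat}]
The operators $\cS_{t,t'}$ are monotone and commute with the addition of constants. By dynamic programming for $\cT^\mu$,
\begin{equation}
\label{sub}
\cS_{t,t''}\le\cS_{t,t'}\cS_{t',t''},\qquad t<t'<t''.
\end{equation}
So $\Pi^p_t$ is nondecreasing in $p$ and dominates $\cS_{t,T}G$. Use the same control from two initial points, and shift the flow by Lemma \ref{lem-flow} (ii). This shows that $\cS_{t,t'}$ increases the Lipschitz constant in $(x,m)$ by at most $C(t'-t)$, and gives \eqref{Pireg} for $t=t'$.

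Next let $t<t'$ be grid times. By \eqref{sub} and Lemma \ref{lem-flow} (i),
\[
\Pi^p_t\ge\cS_{t,t'}\Pi^p_{t'}\ge\Pi^p_{t'}-C(t'-t)^{1/2}.
\]
For the upper bound, let the player use the constant control $\alpha_0$. Since attainable flows can be concatenated, backward induction on $t$ gives
\[
\Pi^p_t(x,m)\le\|L\|_\infty(t'-t)+\int\sup_{\mu\in\cM_{t,t'}(m)}\Pi^p_{t'}(x+y,\mu_{t'})\,g_{t'-t}(dy)\le\Pi^p_{t'}(x,m)+C(t'-t)^{1/2}.
\]
This proves \eqref{Pireg}. The increasing limit of $\Pi^p$ is defined at dyadic times and satisfies \eqref{Pireg}, so it extends to a function $\Pi$ on $[0,T]\times\T^d\times\cP$. The convergence is uniform by equicontinuity and compactness.
\end{proof}

\end{document}
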